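\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}{Remark}[section]
\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\tb}{\tilde b}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cG}{\mathcal{G}}
\DeclareMathOperator*{\osc}{osc}
\numberwithin{equation}{section}
\allowdisplaybreaks

\begin{document}
\title{Generic loss of regularity and necessity of the Diophantine condition for the 3D MHD equations without magnetic diffusion}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
On the three-dimensional torus, a constant magnetic field satisfying the Diophantine condition is known to be asymptotically stable for the viscous MHD equations without magnetic diffusion. Stability of the other constant fields has remained open, as has the large-time behavior of typical solutions, for which Parker predicted singular currents. We prove that loss of regularity is generic. For a $C^\infty$-residual set of initial fields having an elliptic closed field line, and for every initial velocity, either the solution breaks down in finite time, or the density degenerates, or the current is unbounded in every H\"older space. We also prove that a constant field is stable if and only if it is Diophantine. Every other constant field, including $0$ and $e_3$, has arbitrarily small smooth perturbations for which the same alternative holds with the $L^2$ norm of the current. The results cover both compressible and incompressible flow. The main tool is a new obstruction to relaxation, based on linking numbers and periods of closed field lines, which survives the degeneration of the particle flow.
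\end{abstract}

\section{Introduction}
\subsection{Background and Motivation}

We study the isentropic compressible MHD system without magnetic diffusion on $\T^3=\R^3/\Z^3$:
\begin{equation}\label{mhd}
\left\{\begin{array}{l}
\rho_t+\nabla\cdot(\rho u)=0,\\
\rho u_t+\rho u\cdot\nabla u-\mu\Delta u-\lambda\nabla\nabla\cdot u+\nabla P(\rho)=J\times b,\qquad J=\nabla\times b,\\
b_t=\nabla\times(u\times b),\qquad \nabla\cdot b=0,\\
(\rho,u,b)|_{t=0}=(\rho_0,u_0,b_0).
\end{array}\right.
\end{equation}
Here $\rho$ is the density, $u$ the velocity, $b$ the magnetic field and $J$ the current. We assume that $\mu>0$ and $\mu+\lambda>0$, and that $P$ is smooth on $(0,\infty)$ with $P'>0$ and $P'(1)=1$. Smooth data with $\rho_0>0$ determine a unique smooth solution on a maximal interval $[0,T^*)$, see \cite{Ka}. The \emph{incompressible system} is obtained by setting $\rho\equiv1$ and replacing $P(\rho)$ by an unknown pressure.

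Viscosity removes energy as long as the fluid deforms, while the field lines are frozen into the fluid. Following Arnold and Moffatt \cite{AK,Mo}, one therefore expects the field to relax to a magnetostatic equilibrium, that is, to a solution of $J\times b=\nabla p$. Parker \cite{Pa} argued that a typical field has no smooth equilibrium to relax to, so that its current must become singular.

Most rigorous work on the evolution goes in the opposite direction and proves stability of a constant field $\tb$. In the plane this was done for \eqref{mhd} by Wu and Wu \cite{WW}. On $\T^3$ the usual hypothesis is the following.

\smallskip\noindent
{\bf Diophantine condition}: there are $c>0$ and $r>2$ such that
\begin{equation}\label{dio}
|\tb\cdot k|\ge c|k|^{-r}\qquad\text{for all }k\in\Z^3\setminus\{0\}.
\end{equation}
Chen, Zhang and Zhou \cite{CZZ} used \eqref{dio} for the incompressible system, and Wu and Zhai treated \eqref{mhd}.

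\smallskip\noindent
{\bf Theorem [Wu--Zhai, \cite{WZ}].} {\it Let $\tb$ satisfy \eqref{dio} and let $m\ge4r+7$. If
\begin{equation}\label{means}
\int\rho_0\,dx=1,\qquad\int\rho_0u_0\,dx=0,\qquad\int b_0\,dx=\tb,
\end{equation}
and $\|(\rho_0-1,u_0,b_0-\tb)\|_{H^m}$ is small enough, then $T^*=\infty$ and
$\|(\rho-1,u,b-\tb)(t)\|_{H^{r+4}}\le C(1+t)^{-3/2}$.}

\smallskip
Jiu, Liu and Xie \cite{JLX} lowered the regularity to $m>3r+3$ and treated all dimensions. For $\tb=e_3$, stability is known under a reflection symmetry, by Pan, Zhou and Zhu \cite{PZZ} for incompressible flow and by Li, Li, Wu and Xu \cite{LLWX} for \eqref{mhd}. Without symmetry, the stability of such fields on $\T^3$ is listed as open in \cite{JLX,LLWX}. Ciampa and Luc\`a \cite{CL} constructed incompressible solutions that converge to any given small equilibrium, and they list the stability of $\tb=0$ as open.

Less is known in Parker's direction. Cieliebak and Volkov \cite{CV} found divergence-free fields that cannot be deformed into a smooth equilibrium. Enciso and Peralta-Salas \cite{EP} found, in axisymmetric toroidal domains, a locally generic set of fields that are not topologically equivalent to any equilibrium. These results do not exclude that $b(t)$ converges smoothly to an equilibrium with a different topology. For Moffatt's model equation, Beekie, Friedlander and Vicol \cite{BFV} gave translation-invariant examples in which the current grows.

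This leaves two questions. Is \eqref{dio} really needed for stability? And is smooth relaxation the rule or the exception? We show that \eqref{dio} is necessary, and that smooth relaxation is exceptional among fields with an elliptic closed field line.

\subsection{Main results}

Let $\cB$ be the space of smooth divergence-free fields on $\T^3$ with the $C^\infty$ topology, and let $\cB(\tb)$ consist of those with mean $\tb$. A \emph{magnetic axis} is a closed field line whose linearized Poincar\'e map has non-real eigenvalues. The fields having a magnetic axis form an open set $\cE\subset\cB$. We put $\cE(\tb)=\cE\cap\cB(\tb)$. All of these are Baire spaces.

\begin{theorem}\label{generic}
Let $\rho_0>0$ be smooth and let $\tb\in\R^3$. There is a residual subset of $\cE(\tb)$ such that, for each $b_0$ in this subset and every smooth $u_0$, the solution of \eqref{mhd} has one of the following properties:
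\begin{itemize}
\item[(a)] $T^*<\infty$;
\item[(b)] $T^*=\infty$ and $\sup_{t\ge0}\|\log\rho(t)\|_{L^\infty}=\infty$;
\item[(c)] $T^*=\infty$ and $\limsup_{t\to\infty}\|J(t)\|_{C^\alpha}=\infty$ for every $\alpha\in(0,1)$.
\end{itemize}
The same is true with $\cE$ in place of $\cE(\tb)$.
\end{theorem}

Near a non-Diophantine field we obtain growth of the current itself.

\begin{theorem}\label{sheet}
Suppose that $\tb$ does not satisfy the Diophantine condition. For every integer $m\ge1$ and every $\varepsilon>0$ there is $b_0\in\cE(\tb)$ with $\|b_0-\tb\|_{C^m}<\varepsilon$ such that the solution with data $(1,0,b_0)$ satisfies
\begin{equation}\label{growth}
T^*<\infty\qquad\text{or}\qquad\lim_{t\to\infty}\ \sup_{t\le s\le t+1}\big(\|\log\rho(s)\|_{L^\infty}+\|J(s)\|_{L^2}\big)=\infty.
\end{equation}
\end{theorem}

\begin{theorem}\label{iff}
For $\tb\in\R^3$ the following are equivalent.
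\begin{itemize}
\item[(i)] $\tb$ satisfies the Diophantine condition.
\item[(ii)] For some $m$, all smooth data that satisfy \eqref{means} and are close enough to $(1,0,\tb)$ in $H^m$ give global solutions converging to $(1,0,\tb)$ in $H^3$.
\item[(iii)] For some $m$, all smooth data that satisfy \eqref{means} and are close enough to $(1,0,\tb)$ in $H^m$ give global solutions with $\sup_t(\|\log\rho\|_{L^\infty}+\|J\|_{L^2})<\infty$.
\end{itemize}
\end{theorem}

\begin{remark}
The three theorems also hold for the incompressible system, where alternative (b) and the terms $\log\rho$ disappear. See Subsection \ref{incomp}.
\end{remark}

\begin{remark}
Theorem \ref{generic} requires neither smallness nor symmetry, and (c) implies that $b$ is unbounded in $H^s$ for every $s>5/2$. Together with Theorem \ref{sheet}, it shows that every neighborhood of a non-Diophantine $\tb$ in $\cB(\tb)$ contains a nonempty open set in which loss of regularity is generic.
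\end{remark}

\begin{remark}
The set $\cE$ is open and dense in $\cB$ for the $C^1$ topology. Indeed, a $C^1$-generic divergence-free field is Anosov or has elliptic closed orbits \cite{AB}, and $\T^3$ carries no Anosov flow \cite{PT}. Some hypothesis on $b_0$ is needed in $\cB(\tb)$, by the Wu--Zhai theorem.
\end{remark}

\begin{remark}\label{explicit}
For $\tb=\tb_3e_3$, including $\tb=0$, the alternative \eqref{growth} holds for every $\varepsilon>0$ with the explicit field
\begin{equation}\label{cell}
b_0=\tb+\varepsilon\big(\sin2\pi x_1\cos2\pi x_2,\ -\cos2\pi x_1\sin2\pi x_2,\ \sin2\pi x_1\big).
\end{equation}
For the incompressible system this solution is global, so its current is unbounded in $L^2$.
\end{remark}

\begin{remark}
Apart from this last example, we do not decide which alternative occurs. In particular, we do not settle global existence for small smooth data. Nor do we prove Parker's prediction in its strongest form: for generic data we obtain growth of the H\"older norms of $J$, not of $\|J\|_{L^\infty}$.
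\end{remark}

\subsection{Challenges and methodology}

{\bf Proof scheme}: A solution that avoids (a)--(c) accumulates at $C^{1,\alpha}$ equilibria, at a rate depending only on its bounds. By Baire's theorem it is then enough to find, for each compact family of equilibria, a dense set of fields whose frozen-in deformations stay away from that family. Category arguments have been used in a similar spirit for the 2D Euler equations, see \cite{DE}.

{\bf Main difficulty}: The particle flow may degenerate as $t\to\infty$, so a limiting equilibrium need not be conjugate to $b_0$. We can use only quantities that survive this degeneration. We use mass, flux, and the periods and linking numbers of closed field lines.

{\bf The obstruction}: Near a magnetic axis, a small perturbation creates a tube of closed field lines. We prescribe their period to be constant on one part of the tube, but not on all of it. Next we divide the cross-section of the tube by a fine net, and insert in each cell a long closed line that runs along the boundary of the cell. Linking numbers force these finitely many lines to pass near every point of the net, however the tube is deformed. Since the net is connected, a continuous function that is constant on each of these lines is almost constant on the part of the tube covered by the net.

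We apply this first to the pressure and then, using a second and finer net, to $J\cdot b/|b|^2$. These are the two first integrals in Arnold's description of equilibria \cite{AK}. In the limit we obtain an open set on which $\nabla\times b=\kappa b$ with $\kappa$ constant. There the field and its period function are analytic, and this contradicts the prescribed periods.

{\bf Non-Diophantine fields}: A near-resonance $\tb\cdot k\approx0$ allows us to create a magnetic island that is invariant in a rational direction. In a limiting equilibrium, the ratio of the field in this direction to the density is constant on flux surfaces, and conservation laws determine its values. At the separatrix these values have only a logarithmic modulus of continuity. Current sheets on separatrices were predicted in the physics literature, see \cite{LW}, and translation invariance was also used in \cite{BFV}.

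\subsection{Organization of the paper}
Section 2 collects facts on deformations and equilibria. Section 3 shows that bounded solutions approach equilibria at a uniform rate. Section 4 constructs the obstruction and proves Theorem \ref{generic}. Section 5 proves Theorems \ref{sheet} and \ref{iff} and treats the incompressible system.

\section{Preliminaries}

In Sections 2--4 the initial density $\rho_0$ is fixed. We write $d$ for the distance on $\T^3$, and $\nabla^\perp=(-\partial_2,\partial_1)$. To a pair $(\rho,b)$ we associate the vector field and the closed two-form
\[
X=b/\rho,\qquad \beta=\iota_b(dx)=\iota_X(\rho\,dx).
\]
The \emph{period} of a closed field line always refers to the flow of $X$. The \emph{flux} of a contractible loop is the integral of $\beta$ over a spanning disc. Lifting to $\R^3$ shows that it does not depend on the disc.

The \emph{deformation} of $(\rho_0,b_0)$ by an orientation-preserving diffeomorphism $\Phi$ of $\T^3$ is the pair $(\rho,b)$ defined by
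\begin{equation}\label{deform}
(\rho\circ\Phi)\det D\Phi=\rho_0,\qquad X\circ\Phi=D\Phi\,X_0.
\end{equation}
Thus $\Phi$ conjugates the flows of $X_0$ and $X$, and $\Phi^*\beta=\beta_0$. It preserves masses, periods and fluxes. For a solution of \eqref{mhd}, the pair $(\rho,b)(t)$ is the deformation by the particle flow $\Phi_t$ of $u$.

Let $M\ge2$ be an integer and put $\alpha=1/M$. Let $\cK_M$ be the set of pairs $(\bar\rho,\bar b)$ such that
\[
\|\log\bar\rho\|_{L^\infty}+\|\bar b\|_{C^{1,\alpha}}\le M,\qquad\nabla\cdot\bar b=0,\qquad\bar J\times\bar b=\nabla\bar p,\quad\text{where }\bar p=P(\bar\rho).
\]
This set is compact in $C^0\times C^1$, and the pressures $\bar p$ are bounded in $C^{1,\alpha}$. There is $L=L(M)$ that bounds both the supremum and the Lipschitz constant of $\bar X=\bar b/\bar\rho$.

An \emph{$\eta$-relaxation} of $b_0$ is a triple $(\Phi,\bar\rho,\bar b)$ with $(\bar\rho,\bar b)\in\cK_M$ such that the deformation \eqref{deform} satisfies
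\[
\|\rho-\bar\rho\|_{L^\infty}+\|X-\bar X\|_{L^\infty}\le\eta.
\]
We call $b_0$ \emph{$M$-relaxable} if it has an $\eta$-relaxation for every $\eta>0$. No bound is imposed on $\Phi$.

\begin{lemma}\label{flows}
For an $\eta$-relaxation, the flows $\varphi_t$ of $X$ and $\bar\varphi_t$ of $\bar X$ satisfy
\begin{gather}
\max\{d(\varphi_tx,\bar\varphi_tx'),\,d(\varphi_tx,\varphi_tx')\}\le e^{L|t|}\big(d(x,x')+2\eta|t|\big),\label{gron}\\
|\bar X(\bar\varphi_tx)|\ge e^{-L|t|}|\bar X(x)|,\label{speed}\\
d(\bar\varphi_tx,x)\ge\tfrac12|t||\bar X(x)|\qquad\text{for }|t|\le t_*:=1/(4L).\label{short}
\end{gather}
\end{lemma}
\begin{proof}
Gronwall's inequality gives \eqref{gron}, \eqref{speed} and $|\bar X(\bar\varphi_tx)-\bar X(x)|\le(e^{L|t|}-1)|\bar X(x)|$. The last bound gives \eqref{short}, because $e^{1/4}-1<1/2$ and the path has length at most $1/4$.
\end{proof}

\begin{lemma}\label{kappa}
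Let $(\bar\rho,\bar b)\in\cK_M$ and put $\bar\kappa=\bar J\cdot\bar b/|\bar b|^2$ on $\{\bar b\ne0\}$. Then $\bar X\cdot\nabla\bar p=0$, and along the nonconstant orbits of $\bar X$,
\[
\Big|\frac{d\bar\kappa}{dt}\Big|\le C(M)\,|\bar b|^{-2}|\nabla\bar p|.
\]
\end{lemma}
\begin{proof}
The equilibrium equation gives $\bar b\cdot\nabla\bar p=\bar J\cdot\nabla\bar p=0$ and $\bar J=\bar\kappa\bar b+|\bar b|^{-2}\bar b\times\nabla\bar p$. The fields $\bar J$ and $\bar b\times\nabla\bar p=\bar p\bar J-\nabla\times(\bar p\bar b)$ are divergence-free in distributions. Hence
\[
\nabla\cdot(\bar\kappa\bar b)=f:=-(\bar b\times\nabla\bar p)\cdot\nabla|\bar b|^{-2}\qquad\text{on }\{\bar b\neq0\}.
\]
The flow $\phi_t$ of $\bar b$ is $C^1$ and preserves volume. Testing with $\zeta\circ\phi_{-t}$, where $\zeta\in C_c^1(\{\bar b\ne0\})$, we find $\bar\kappa\circ\phi_t-\bar\kappa=\int_0^tf\circ\phi_s\,ds$. This holds at every point, since both sides are continuous. The change of time from $\bar b$ to $\bar X$ finishes the proof.
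\end{proof}

The next lemma provides our local perturbations.

\begin{lemma}\label{ham}
Let $(y,s)$, $y\in\R^2$, be coordinates on a flow box or a solid torus in which $\beta_0=dy_1\wedge dy_2$ and $X_0=w^{-1}\partial_s$ with $w>0$. Let $h(y,s)$ be smooth and compactly supported there. The field with two-form $\beta_0-d(h\,ds)$ is divergence-free and has the same mean as $b_0$. Its quotient by $\rho_0$ is $w^{-1}(\partial_s+\nabla_y^\perp h)$.
\end{lemma}
\begin{proof}
The added form is exact on $\T^3$, so the added field is a curl. Moreover, $\rho_0\,dx=w\,dy_1\wedge dy_2\wedge ds$. Contracting this form with the stated vector field gives $dy_1\wedge dy_2-d_yh\wedge ds$.
\end{proof}

Finally, we recall two standard consequences of the Littlewood--Paley decomposition, see \cite[Chapters 2 and 7]{BCD}. If $\|\nabla\cdot u\|_{L^\infty}+\|\nabla\times u\|_{L^\infty}\le\Lambda$, then
\begin{equation}\label{logs}
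|u(x)-u(x')|\le C\Lambda\,d(x,x')\log\frac{e}{d(x,x')},\qquad
\|\nabla u\|_{L^\infty}\le C\Lambda\log\Big(e+\frac{\|\nabla^2u\|_{L^6}}{\Lambda}\Big).
\end{equation}

\section{A priori estimates}

\subsection{Energy estimates}
A Galilean change of frame leaves $\rho_0$, $b_0$ and the norms of $\rho$ and $b$ unchanged. We may therefore assume that $\int\rho u\,dx=0$. With $\Pi(\rho)=\rho\int_1^\rho(P(s)-P(1))s^{-2}ds\ge0$, we have
\[
\frac d{dt}\int\Big(\frac12\rho|u|^2+\Pi(\rho)+\frac12|b|^2\Big)dx+\mu\|\nabla u\|_{L^2}^2+\lambda\|\nabla\cdot u\|_{L^2}^2=0.
\]
The dissipation is at least $\min\{\mu,\mu+\lambda\}\|\nabla u\|_{L^2}^2$. Thus every global solution satisfies
\begin{equation}\label{diss}
\int_0^\infty\|\nabla u\|_{L^2}^2\,dt<\infty.
\end{equation}
Since the momentum vanishes, $\|u\|_{H^1}\le C\|\nabla u\|_{L^2}$, with $C$ depending only on a bound for $\|\log\rho\|_{L^\infty}$.

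A dot denotes the material derivative $\partial_t+u\cdot\nabla$. The next lemma adapts the estimates of Hoff \cite{Ho}.

\begin{lemma}\label{hoff}
If $T^*=\infty$ and $\sup_t(\|\log\rho\|_{L^\infty}+\|b\|_{L^\infty})<\infty$, then
\[
\sup_{t\ge0}\int_t^{t+1}\|\dot u\|_{L^6}\,ds<\infty.
\]
\end{lemma}
\begin{proof}
Write the momentum equation as $\rho\dot u=\nabla\cdot\mathsf S$, where
\[
\mathsf S=\mathsf A\nabla u+\mathsf G,\qquad\mathsf A\nabla u=\mu\nabla u+\lambda(\nabla\cdot u)I,\qquad\mathsf G=b\otimes b-\big(P+\tfrac12|b|^2\big)I.
\]
The equations for $\rho$ and $b$ give $|\mathsf G|\le C$ and $|\dot{\mathsf G}|\le C|\nabla u|$. Elliptic regularity gives
\begin{equation}\label{L6}
\|\nabla u\|_{L^6}\le C(1+\|\dot u\|_{L^2}).
\end{equation}
For $C_0$ large, $Y=C_0+\int(\frac12\mathsf A\nabla u+\mathsf G):\nabla u\,dx$ is comparable to $1+\|\nabla u\|_{L^2}^2$. Multiplying the momentum equation by $\dot u$ yields
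\[
Y'+\int\rho|\dot u|^2dx\le C(1+\|\nabla u\|_{L^3}^3)\le C\big(1+\|\nabla u\|_{L^2}^{3/2}\|\nabla u\|_{L^6}^{3/2}\big).
\]
By \eqref{L6} and Young's inequality, $Y'+\frac12\int\rho|\dot u|^2dx\le CY^3$. Hence $Y$ stays below a fixed constant for a fixed time $t_1$ after any instant at which $\|\nabla u\|_{L^2}\le1$. By \eqref{diss}, every sufficiently late interval of length $t_1$ contains such an instant. So $Y$ is bounded, and $Z=1+\int\rho|\dot u|^2dx$ satisfies $\int_t^{t+1}Z\,ds\le C$.

Applying $\partial_t+\nabla\cdot(u\,\cdot)$ to the momentum equation gives
\[
\rho\ddot u_i=\partial_j\big(\dot{\mathsf S}_{ij}+\mathsf S_{ij}\nabla\cdot u-\mathsf S_{ik}\partial_ku_j\big).
\]
The bracket equals $(\mathsf A\nabla\dot u)_{ij}+O(1+|\nabla u|^2)$. We multiply by $\dot u$ and use \eqref{L6} to get
\[
Z'+c\|\nabla\dot u\|_{L^2}^2\le C(1+\|\nabla u\|_{L^4}^4)\le CZ^2.
\]
Thus $Z(t)\le CZ(s)$ whenever $0\le t-s\le1$. Averaging in $s$ shows that $Z$ is bounded. Then $\int_t^{t+1}\|\dot u\|_{H^1}^2ds\le C$, and the lemma follows.
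\end{proof}

\subsection{Control of the particle flow and the density}
We say that a global solution with initial density $\rho_0$ is of \emph{class $M$} if
\begin{equation}\label{class}
\sup_{t\ge0}\Big(\|\log\rho\|_{L^\infty}+\|b\|_{C^{1,1/M}}+\int_t^{t+1}\|\dot u\|_{L^6}ds\Big)+\int_0^\infty\|u\|_{H^1}^2dt\le M.
\end{equation}

\begin{lemma}\label{compact}
Solutions of class $M$ satisfy $\sup_{s\le t}\|D\Phi_s\|_{L^\infty}\le C(M,t)$. The functions $\rho(t)$, taken over all $t\geq 0$ and all solutions of class $M$, are equicontinuous.
\end{lemma}
\begin{proof}
Put $g=P(\rho)-(\mu+\lambda)\nabla\cdot u$, $\omega=\nabla\times u$ and $\Lambda=1+\|\dot u\|_{L^6}$. The momentum equation reads $\nabla g+\mu\nabla\times\omega=J\times b-\rho\dot u$. Therefore $\|g\|_{W^{1,6}}+\|\omega\|_{W^{1,6}}\le C\Lambda$. With $W=\|\nabla\log\rho\|_{L^6}$, it follows that
\[
\|\nabla\cdot u\|_{L^\infty}+\|\omega\|_{L^\infty}\le C\Lambda,\qquad\|\nabla^2u\|_{L^6}\le C(\Lambda+W).
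\]
So \eqref{logs} gives $\|\nabla u\|_{L^\infty}\le C\Lambda\log(e+W)$. The continuity equation is
\begin{equation}\label{damp}
(\mu+\lambda)(\partial_t+u\cdot\nabla)\log\rho+P(\rho)=g.
\end{equation}
Differentiating it, we get $W'\le C\Lambda(e+W)\log(e+W)$. This bounds $W$, then $\int_0^t\|\nabla u\|_{L^\infty}ds$, and then $D\Phi$, in terms of $M$ and $t$.

Let $x(t),x'(t)$ be particle paths, and let $\delta(t)$ be the difference between the values of $\log\rho$ on them. Since $P'>0$ and $W^{1,6}\subset C^{1/2}$, equation \eqref{damp} gives, for $0\le s\le t$,
\[
|\delta(t)|\le e^{-cs}|\delta(t-s)|+C\int_{t-s}^t\Lambda(t')\,d(x(t'),x'(t'))^{1/2}dt'.
\]
Given $\varepsilon>0$, choose $s_0$ with $2Me^{-cs_0}<\varepsilon$ and take $s=\min\{t,s_0\}$. By \eqref{logs} and \eqref{class}, the distance between the paths on $[t-s,t]$ tends to zero with $d(x(t),x'(t))$, uniformly in $t$ and in the solution. Hence the integral is uniformly small. The first term is less than $\varepsilon$ if $s=s_0$. If $s=t$, it is small by the continuity of $\rho_0$.
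\end{proof}

\subsection{Approach to equilibrium}
Let $\cG_M\subset\cB$ be the set of initial magnetic fields of solutions of class $M$. The initial velocity is allowed to vary.

\begin{lemma}\label{closure}
Every field in the closure of $\cG_M$ is $M$-relaxable.
\end{lemma}
\begin{proof}
Fix $\eta>0$. We claim that there is $t_\eta$ such that, for every solution of class $M$, some $\Phi_t$ with $t\le t_\eta$ gives an $\eta$-relaxation.

If not, take for each $n$ a solution for which no $t\le n$ works. Choose a unit interval in $[0,n]$ on which $\int\|u\|_{H^1}^2dt\le M/n$, and translate it to $[0,1]$. We obtain solutions $(\rho_n,u_n,b_n)$ with $u_n\to0$ in $L^2(0,1;H^1)$. By Lemma \ref{compact}, the pairs $(\rho_n,b_n)(s)$ lie in a compact subset of $C^0\times C^1$. The fluxes $\rho_nu_n$ and $u_n\times b_n$ tend to zero in $L^1$. Hence a subsequence converges in $C^0\times C^1$, uniformly in $s$, to a pair $(\bar\rho,\bar b)$ independent of $s$. The momentum equation passes to the limit in distributions and gives $(\bar\rho,\bar b)\in\cK_M$. This is a contradiction.

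Now let $b_0$ be in the closure of $\cG_M$, and let $b_0'\in\cG_M$ be close to it. By the claim and Lemma \ref{compact}, $b_0'$ has an $\eta$-relaxation with $\|D\Phi\|_{L^\infty}\le C(M,t_\eta)$. By \eqref{deform}, the same triple is a $2\eta$-relaxation of $b_0$ once $\|b_0-b_0'\|_{L^\infty}$ is small enough.
\end{proof}

\section{Proof of Theorem \ref{generic}}

In this section $M$ is fixed and $\alpha=1/M$. All perturbations are divergence-free and have mean zero, and ``small'' refers to the $C^\infty$ topology.

\subsection{Tubes of closed field lines}
A \emph{closed tube} is an embedded solid torus, a disc times a circle, whose circles are closed field lines. If a Poincar\'e map has an open set of points with the same minimal period, then the lines through a small disc in this set form a closed tube. Such periodic spots are known to arise near elliptic orbits, see Gelfreich and Turaev \cite{GT}. We give a direct construction.

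\begin{lemma}\label{spot}
Every field with a magnetic axis has arbitrarily small perturbations with a closed tube.
\end{lemma}
\begin{proof}
Let $f$ be the Poincar\'e map of a disc transversal to the axis. We use coordinates $y$, centered at the axis, in which $\beta_0=dy_1\wedge dy_2$. Then $f$ preserves area. By Lemma \ref{ham}, applied in a short flow box based on the disc, we can replace $f$ by $f\circ\chi$ whenever $\chi$ is generated by a small, compactly supported, time-dependent Hamiltonian. We do this three times.

First, we take coordinates in which $Df(0)$ is a rotation, and compose with a small rotation near $0$. This makes the angle an irrational multiple of $2\pi$.

Second, given $N$, Birkhoff's normal form \cite[\S23]{SM} provides area-preserving coordinates in which $f=f_0+O(|y|^N)$. Here $f_0$ rotates $y$ by an angle $\omega(|y|^2)$, and $\omega$ is a polynomial. Adding a term of high degree, we may assume that $\omega$ is not constant. The germ $\chi=f^{-1}\circ f_0$ is joined to the identity by the smooth area-preserving isotopy $y\mapsto s^{-1}\chi(sy)$, whose Hamiltonian is $O(|y|^{N+1})$. We cut off this Hamiltonian at radius $r$. The result tends to zero in $C^N$ as $r\to0$, and it still generates $\chi$ near $0$. Since $N$ is arbitrary, an arbitrarily small perturbation gives $f=f_0$ near $0$.

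Third, choose a small circle about $0$ on which $\omega'\ne0$ and $\omega/2\pi$ is rational, with denominator $q$. Near a point $y_*$ of this circle we have
\[
f^q(\theta,I)=(\theta+H'(I),I),\qquad H(0)=H'(0)=0\ne H''(0),
\]
in action-angle coordinates centered at $y_*$. Write $H=\pm v(I)^2/2$ with $v'\ne0$, and put $\xi=\theta/v'(I)$. The coordinates $(\xi,v)$ preserve area, and $f^q(\xi,v)=(\xi\pm v,v)$. Let $\chi$ be supported near $y_*$ and equal to $(\xi,v)\mapsto(\xi,v\mp\epsilon\xi)$ in a smaller neighborhood. It is generated by $\epsilon$ times a fixed Hamiltonian. Near $y_*$, the map $(f\circ\chi)^q=f^q\circ\chi$ is linear, with determinant $1$ and trace $2-\epsilon$. Take $2-\epsilon=2\cos(2\pi/n)$ with $n$ large. Then all nearby points other than $y_*$ have minimal period $nq$.
\end{proof}

Let $Q=[-3,3]^2$. An \emph{isochronous tube} is a closed tube $S$ with coordinates $(y,s)\in Q\times\R/\tau\Z$ such that
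\begin{equation}\label{iso}
X_0=\partial_s,\qquad\rho_0\,dx=\sigma\,dy_1\wedge dy_2\wedge ds,\qquad\sigma>0\text{ constant}.
\end{equation}
We also require that its circles either are non-contractible in $\T^3$ or have nonzero flux. This will prevent them from shrinking to points.

\begin{lemma}\label{isolem}
Let $S_0$ be a closed tube. An arbitrarily small perturbation supported in $S_0$ produces an isochronous tube $S\subset S_0$ whose circles are nonzero in $H_1(S_0;\Z)$.
\end{lemma}
\begin{proof}
Let $y$ be area coordinates on a cross-section and let $T(y)$ be the period. Parametrize each line by $s\in\R/\Z$, proportionally to time. Then $\beta_0=dy_1\wedge dy_2$ and $X_0=T(y)^{-1}\partial_s$.

If $T$ is not constant, choose area coordinates near one of its regular points so that $T=T(0)+y_1$. Apply Lemma \ref{ham} with $h=\pi n^{-1}|y|^2\zeta(y)$, where $\zeta$ is a cutoff equal to $1$ near $0$ and $n$ is large. Near $y=0$ the lines now rotate by $2\pi/n$ per circuit. Those with $y\neq0$ close after $n$ circuits, and their period is
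\[
\int_0^n\big(T(0)+y_1(s)\big)\,ds=nT(0).
\]
In either case we have a closed tube with constant period $\tau$. Time along the lines and rescaled area coordinates on a small square give \eqref{iso}.

If the circles are contractible and the central one has zero flux, add $\epsilon\,d(\zeta(y)\,ds)$ to the two-form. Near $y=0$ the field is unchanged, but the flux changes by $\epsilon\tau$. Finally, shrink the tube around $y=0$ and rescale $y$.
\end{proof}

\subsection{The net}\label{netsec}
Let $S$ be an isochronous tube of $b_0\in\cB(\tb)$. For $A\subset Q$ we write $\widehat A=A\times\R/\tau\Z$, and $z_y$ denotes the circle over $y$. A neighborhood $U$ of $b_0$ in $\cB(\tb)$ is \emph{adapted} to $S$ if the circles $z_y$ are non-contractible, or if their fluxes are bounded away from zero uniformly for $y\in Q$ and for fields in $U$. Every small enough neighborhood is adapted. Fix an open adapted $U$.

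{\bf The periods}: Let $Q'=[-2,2]^2$ and $Q''=[-1,1]^2$. Choose a smooth function $a_1$ of mean zero, compactly supported in the interior of $Q$, such that
\[
a_1=1\ \text{ on }\partial Q',\qquad a_1\ge1\ \text{ on }Q',\qquad a_1=2\ \text{ on }Q''.
\]
Put $a=1+\delta a_1$ and $T(y)=\tau/a(y)$. We fix $\delta>0$ so small that $a>0$, that $\osc_QT\le t_*$, and that the field $a\,b_0$ lies in $U$. Here $a=1$ outside $S$. The mean of the field is unchanged, because $a_1\,dy_1\wedge dy_2$ is the differential of a compactly supported one-form.

{\bf The cells}: For an integer $j\ge1$, put $r_j=e^{-j}$ and divide $Q$ into $36j^2$ squares $Q_i$ of side $1/j$. The \emph{net} $G$ is the union of their boundaries. In the interior of each $Q_i$ choose a smooth closed disc $D_i$, so that
\begin{equation}\label{thin}
\Big|Q\setminus\bigcup_iD_i\Big|\le r_j^4.
\end{equation}
Choose also an outer collar $R_i=\{1\le\varrho_i\le2\}$ of $D_i$ in the interior of $Q_i$. Here $\varrho_i$ is smooth and has no critical points, and its level sets are Jordan curves with $\partial D_i=\{\varrho_i=1\}$. Fix $\zeta\in C_c^\infty(1,2)$ equal to $1$ near $3/2$. On $R_i$ set
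\[
h=\int_{\varrho_i}^2\zeta(r)A_i(r)\,dr,\qquad A_i(r)=\frac1\tau\oint_{\varrho_i=r}\frac{a\,dl}{|\nabla\varrho_i|}.
\]
Extend $h$ smoothly by a constant on each $D_i$ and by zero elsewhere. Define
\begin{equation}\label{bj}
b^j=\rho_0\big(a(y)\partial_s+q^{-1}\nabla^\perp h(y)\big)\ \text{ in }S,\qquad b^j=b_0\ \text{ outside }S.
\end{equation}
Its two-form differs from that of $a\,b_0$ by $-\sigma q^{-1}d(h\,ds)$. We choose the integer $q=q_j\ge2$ so large that $b^j\in U$.

For $y\in G\cup\bigcup_iD_i$, the circle $z_y$ is a closed line of $b^j$ with period $T(y)$. On a level curve $\{\varrho_i=r\}$ with $\zeta(r)=1$, the coordinate $s$ advances during one revolution of $y$ by
\[
q\oint\frac{a\,dl}{|\nabla h|}=q\tau.
\]
Hence the interior of $\widehat{R_i}$ contains a closed tube $S_i$ whose lines go once around $D_i$ and $q$ times along $S$.

The next lemma is the core of the proof. We write $[g]_\alpha$ for the H\"older seminorm with respect to $d$.

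\begin{lemma}\label{net}
There are positive constants $c,C,j_0$ and a sequence $\varepsilon_j\to0$, depending only on $M$, $S$, $U$ and $a$, with the following property. Let $j\ge j_0$, and let $b_0'\in U$ agree with $b^j$ on $S\setminus\bigcup_iS_i$. For each $i$, let $\gamma_i\subset S_i$ be a closed line of $b_0'$ that is nonzero in $H_1(S_i;\Z)$. Let $(\Phi,\bar\rho,\bar b)$ be an $\eta$-relaxation of $b_0'$ with $\eta\le r_j$. Then:
\begin{itemize}
\item[(i)] every point of $\Phi(\widehat{Q_i})$ is within $Cj^{-2/3}$ of $\Phi(\widehat{\partial Q_i})$;
\item[(ii)] $|\bar X|\ge c$ on $\Phi(S)$;
\item[(iii)] every $\alpha$-H\"older function $g$ on $\Phi(S)$ satisfies
\begin{equation}\label{oscineq}
\osc_{\Phi(\widehat{Q'})}g\le\sum_i\osc_{\Phi(\gamma_i)}g+C\big(j^2r_j^\alpha+j^{-2\alpha/3}\big)[g]_\alpha;
\end{equation}
\item[(iv)] if $\eta$ times the sum of the periods of the $\gamma_i$ is at most $1/j$, then
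\[
\osc_{\Phi(\widehat{Q'})}\bar p+\max_{\Phi(z_0)}|\nabla\bar p|\le\varepsilon_j.
\]
\end{itemize}
\end{lemma}
\begin{proof}
{\bf Volumes}: For $j$ large the deformed density is bounded above and below. By \eqref{iso}, the volume of $\Phi(\widehat A)$ is therefore comparable to the area of $A$. In particular, $\Phi(\widehat{Q_i})$ contains no ball of radius $Cj^{-2/3}$. This proves (i).

{\bf Absence of zeros}: Let $y\in G$. The loop $\Phi(z_y)$ has length at least $c$. This is clear if it is non-contractible. Otherwise we span its lift by a cone, and find that its flux is at most $\|b\|_{L^\infty}$ times the square of its length. The flux is bounded below, since $U$ is adapted.

The period of the loop is $T(y)\le C$, so $|X|\ge c$ at one of its points. By \eqref{gron} and \eqref{speed}, $|\bar X|\ge c$ on the whole loop for $j$ large, with a smaller $c$. Together with (i), this proves (ii).

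{\bf Periods}: Let $y,y'\in G\cup\bigcup_iD_i$, and let $x\in\Phi(z_y)$ and $x'\in\Phi(z_{y'})$. Write $T=T(y)$ and $T'=T(y')$. By \eqref{gron},
\[
d(\varphi_{T'-T}x,x)=d(\varphi_{T'}x,x)\le d(\varphi_{T'}x,\varphi_{T'}x')+d(x',x)\le C\big(d(x,x')+\eta\big).
\]
Since $|T'-T|\le t_*$, we deduce from \eqref{gron}, \eqref{short} and (ii) that
\begin{equation}\label{period}
|T(y)-T(y')|\le C\big(d(x,x')+\eta\big).
\end{equation}
Let $G'=G\cap Q'$. We have $T=\tau$ on $\partial Q$ and $T\le\tau/(1+\delta)$ on $G'$. So for $j$ large, $\Phi(\widehat{G'})$ is at distance at least $c$ from the boundary of $\Phi(S)$. In the same way, $\Phi(z_0)$ is at distance at least $c$ from the boundary of $\Phi(\widehat{Q'})$. Thus
\begin{equation}\label{balls}
B(x,c)\subset\Phi(S)\ \text{ for }x\in\Phi(\widehat{G'}),\qquad B(x,c)\subset\Phi(\widehat{Q'})\ \text{ for }x\in\Phi(z_0).
\end{equation}

{\bf Linking}: Let $x\in\Phi(z_y)$ with $y\in G'$. The ball $B(x,r_j)$ lies in $\Phi(S)$ and has volume of order $r_j^3$. By \eqref{thin}, it contains a point $x'\in\Phi(z_{y'})$ with $y'\in D_i$ for some $i$. By \eqref{gron} and \eqref{period}, the loops
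\[
\theta\mapsto\varphi_{\theta T(y)}x,\qquad\theta\mapsto\varphi_{\theta T(y')}x',\qquad0\le\theta\le1,
\]
stay within $Cr_j$ of each other. Joining corresponding points by shortest segments gives a homotopy from $\Phi(z_y)$ to $\Phi(z_{y'})$.

We claim that this homotopy meets $\Phi(\gamma_i)$. Let $\gamma_i$ represent $n\ne0$ times a circle of $S_i$, and let $\ell$ be a path in $Q$ from $y$ to $y'$. The projection of $\gamma_i$ to $Q$ has winding number $0$ about $y$ and $\pm n$ about $y'$. So the annulus $\widehat\ell$ has intersection number $\pm n$ with $\gamma_i$. If the homotopy missed $\Phi(\gamma_i)$, its pullback by $\Phi$ and the annulus $\widehat\ell$ would form a two-cycle in $\T^3$ having intersection number $\pm n$ with $\gamma_i$. But $[\gamma_i]=nq[z_0]$ in $H_1(\T^3;\Z)$, so this number is divisible by $nq$. This is impossible, since $q\ge2$.

Hence $\Phi(\gamma_i)$ passes within $Cr_j$ of some point $\varphi_{\theta T(y)}x$. Flowing backward and using \eqref{gron}, we obtain
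\[
d\Big(x,\bigcup_i\Phi(\gamma_i)\Big)\le Cr_j\qquad\text{for all }x\in\Phi(\widehat{G'}).
\]
The set $\widehat{G'}$ is connected, so $g(\Phi(\widehat{G'}))$ is an interval. It is covered by the $C[g]_\alpha r_j^\alpha$-neighborhoods of the $36j^2$ intervals $g(\Phi(\gamma_i))$. Adding their lengths and using (i), we get \eqref{oscineq}.

{\bf Pressure}: By Lemma \ref{kappa}, $|X\cdot\nabla\bar p|\le C\eta$. Under the hypothesis of (iv), the sum in \eqref{oscineq} for $g=\bar p$ is therefore at most $C/j$. So the oscillation of $\bar p$ on $\Phi(\widehat{Q'})$ tends to zero at a uniform rate. Since $\bar p$ is bounded in $C^{1,\alpha}$, interpolation on the second family of balls in \eqref{balls} gives the same conclusion for $\nabla\bar p$ on $\Phi(z_0)$.
\end{proof}

\subsection{Fields that cannot relax}

\begin{proposition}\label{dense}
Every nonempty open subset of $\cE(\tb)$ contains a field that is not $M$-relaxable.
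\end{proposition}
\begin{proof}
Suppose that all fields in a nonempty open set $U\subset\cE(\tb)$ are $M$-relaxable. By Lemmas \ref{spot} and \ref{isolem}, some $b_0\in U$ has an isochronous tube $S$. Shrink $U$ so that it is adapted to $S$, and construct $a$, $b^j$ and $S_i$ as in Subsection \ref{netsec}.

{\bf The second net}: We want to apply \eqref{oscineq} to $\bar\kappa$. By Lemma \ref{kappa}, this requires $\nabla\bar p$ to be small on $\Phi(\gamma_i)$, even after multiplication by the long period of $\gamma_i$. We arrange this by repeating the construction inside each $S_i$.

Fix $j\ge j_0$. Apply Lemma \ref{isolem} to $b^j$ in the tubes $S_i$, one after another. Take each perturbation so small that the fluxes made nonzero earlier remain nonzero. We obtain a field in $U$ with isochronous tubes $S^{(i)}\subset S_i$. Choose an open neighborhood $U'\subset U$ of this field that is adapted to all of them.

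Now carry out the construction of Subsection \ref{netsec} in all the tubes $S^{(i)}$ at once, with a new index $l$ in place of $j$. Choose the parameters $\delta$, independently of $l$, and then the parameters $q^{-1}$ so small that the resulting field $b^{j,l}$ lies in $U'$. Let $\gamma_i$ be the central circle of $S^{(i)}$. It is a closed line of $b^{j,l}$, it is nonzero in $H_1(S_i;\Z)$, and its period does not depend on $l$.

Take an $\eta$-relaxation $(\Phi,\bar\rho,\bar b)$ of $b^{j,l}$, with $l$ large and $\eta$ small in terms of $j$ and $l$. Apply Lemma \ref{net}(iv) in $S^{(i)}$, using one closed line from each of the small closed tubes constructed there. This gives
\[
\max_i\max_{\Phi(\gamma_i)}|\nabla\bar p|\le\varepsilon_{j,l},\qquad\text{where }\lim_{l\to\infty}\varepsilon_{j,l}=0.
\]
Lemma \ref{net} also applies in $S$, with $b_0'=b^{j,l}$ and the lines $\gamma_i$. In particular, $|\bar X|\ge c$ on $\Phi(S)$. Hence $[\bar\kappa]_\alpha\le C$ on a neighborhood of $\Phi(S)$ of fixed width, with $C$ independent of $j$ and $l$.

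By \eqref{gron}, an orbit of $\bar X$ starting on $\Phi(\gamma_i)$ follows this curve within $C_j\eta$ for one period. Lemma \ref{kappa} then yields
\[
\sum_i\osc_{\Phi(\gamma_i)}\bar\kappa\le C_j(\varepsilon_{j,l}+\eta^\alpha),
\]
where $C_j$ does not depend on $l$. We choose $l$, and then $\eta\le r_j$, so that the right side is at most $1/j$ and Lemma \ref{net}(iv) applies in $S$. Denote the resulting relaxation by $(\Phi_j,\bar\rho_j,\bar b_j)$. Parts (iii) and (iv) of the lemma give
\begin{equation}\label{flat}
\osc_{\Phi_j(\widehat{Q'})}\bar p_j+\osc_{\Phi_j(\widehat{Q'})}\bar\kappa_j\longrightarrow0\qquad\text{as }j\to\infty.
\end{equation}

{\bf Passage to the limit}: Along a subsequence, $(\bar\rho_j,\bar b_j)$ converges in $C^0\times C^1$ to some $(\bar\rho,\bar b)\in\cK_M$, and
\[
\Phi_j(\widehat{Q'})\to K',\qquad\Phi_j(\widehat{Q''})\to K'',\qquad\Phi_j(\widehat{\partial Q'})\to K_\partial
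\]
in the Hausdorff distance. The sets on the left are invariant under the deformed flows. By \eqref{gron}, their limits are invariant under the flow $\bar\varphi$ of $\bar X$. On $K'$ we have $|\bar X|\ge c$. By \eqref{flat}, $\bar p$ and $\bar\kappa$ are constant on $K'$, and hence so is $\bar\rho$.

The invariant set $\Omega=K'\setminus K_\partial$ is open. Indeed, for $j$ large, a small ball about a point of $\Omega$ meets $\Phi_j(\widehat{Q'})$ and misses its boundary, so it is contained in $\Phi_j(\widehat{Q'})$. On $\Omega$ we have $\bar J\times\bar b=0$, and so
\[
\nabla\times\bar b=\bar\kappa\bar b,\qquad-\Delta\bar b=\bar\kappa^2\bar b.
\]
Therefore $\bar X$ is real analytic on $\Omega$.

{\bf The period function}: By Lemma \ref{net}(i), each $x\in K'$ is a limit of points of $\Phi_j(z_{y_j})$ with $y_j$ in the $j$-th net and in $Q'$. If $\bar T$ is any limit point of $T(y_j)$, then \eqref{gron} gives $\bar\varphi_{\bar T}x=x$. The interval $T(Q)$ has length at most $t_*$, so by \eqref{short} it contains only one such return time of $x$. This defines a function $\bar T:K'\to T(Q)$. Its graph is closed, so it is continuous. For $x\in K''$ we can take $y_j\in Q''$, and for $x\in K_\partial$ we can take $y_j\in\partial Q'$. Hence
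\begin{equation}\label{two}
\bar T=\frac\tau{1+2\delta}\ \text{ on }K'',\qquad\bar T=\frac\tau{1+\delta}\ \text{ on }K_\partial.
\end{equation}
In a chart near $x_0\in\Omega$, the number $t=\bar T(x)$ solves the analytic equation $(\bar\varphi_tx-x)\cdot\bar X(x_0)=0$. The derivative of the left side in $t$ at $(\bar T(x_0),x_0)$ is $|\bar X(x_0)|^2\ne0$. So $\bar T$ is analytic on $\Omega$.

By \eqref{two}, $K''\subset\Omega$. Moreover, $|K''|\ge\limsup_j|\Phi_j(\widehat{Q''})|>0$. Thus some component $\Omega_0$ of $\Omega$ meets $K''$ in a set of positive measure. By analyticity, $\bar T=\tau/(1+2\delta)$ on $\Omega_0$, and therefore on its closure. Since $K_\partial$ is not empty, $\Omega_0$ has a boundary point, and this point lies in $K_\partial$. This contradicts \eqref{two}.
\end{proof}

\subsection{Completion of the proof}
\begin{proof}[Proof of Theorem \ref{generic}]
By Lemma \ref{closure} and Proposition \ref{dense}, the closure of $\cG_M$ contains no nonempty open subset of $\cE(\tb)$. As $\tb$ is arbitrary, it contains no nonempty open subset of $\cE$ either. Hence the complement of $\bigcup_M\cG_M$ is residual in both spaces.

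Suppose that a solution has none of the properties (a)--(c). Then it is global, $\log\rho$ is bounded, and $J$ is bounded in some H\"older space. The mean of $b$ is conserved, so Schauder estimates bound $b$ in $C^{1,1/M}$ for $M$ large. By \eqref{diss} and Lemma \ref{hoff}, in the frame of zero momentum the solution is of class $M$ for some $M$. Thus $b_0\in\bigcup_M\cG_M$.
\end{proof}

\section{Proofs of Theorems \ref{sheet} and \ref{iff}}

\subsection{Growth of the current at a separatrix}
Let $\xi\in\Z^3\setminus\{0\}$ and $e=\xi/|\xi|$. Use positively oriented orthonormal coordinates with $e$ as the third direction. Functions on $\T^3$ that do not depend on $x_3$ are functions on a two-torus $\T_e$, the quotient of $e^\perp$ by the projection of $\Z^3$. A divergence-free field of this kind has the form $b=(\nabla^\perp\psi,b_3)$, where $\psi$ is a function on $\R^2$ with periodic gradient.

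A \emph{separatrix loop} of $\psi_0$ is a Jordan curve $\Gamma_0\subset\{\psi_0=0\}$ with the following properties. It consists of finitely many nondegenerate saddles, at least one, and of orbits of $\nabla^\perp\psi_0$ joining them. The closed disc that it bounds embeds in $\T_e$. An inner neighborhood of $\Gamma_0$ is filled by nested regular closed level curves $\Gamma_c\subset\{\psi_0=-c\}$, $0<c<c_0<1/2$, which converge to $\Gamma_0$ as $c\to0$.

\begin{lemma}\label{sep}
Let $b_0=(\nabla^\perp\psi_0,b_{0,3})$, and let $\Gamma_0$ be a separatrix loop of $\psi_0$. Assume that $b_{0,3}$ takes the same value $\theta_*$ at all saddles on $\Gamma_0$, and that
\begin{equation}\label{Nne}
N:=\int_{\Gamma_0}\frac{b_{0,3}-\theta_*}{|\nabla\psi_0|}\,dl\ne0.
\end{equation}
Then the solution with data $(1,0,b_0)$ satisfies \eqref{growth}.
\end{lemma}
\begin{proof}
{\bf Conserved quantities}: By uniqueness, the solution does not depend on $x_3$. Writing $u=(v,u_3)$, we have
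\[
\psi_t+v\cdot\nabla\psi=0,\qquad\partial_tb_3+\nabla\cdot(b_3v)=\nabla\cdot(u_3\nabla^\perp\psi).
\]
So the integrals of $\rho$ and $b_3$ inside the transported curve $\Gamma_c(t)$ are conserved. Differentiating in $c$, we see that
\[
\mathcal T(c)=\oint_{\Gamma_c(t)}\frac{\rho\,dl}{|\nabla\psi|},\qquad\theta(c)=\frac1{\mathcal T(c)}\oint_{\Gamma_c(t)}\frac{b_3\,dl}{|\nabla\psi|}
\]
do not depend on $t$. We evaluate them at $t=0$. By the Morse lemma, $\mathcal T(c)$ is comparable to $\log(1/c)$. The integrand in \eqref{Nne} is bounded near the saddles, and hence
\begin{equation}\label{loglaw}
\theta(c)-\theta_*=\frac{N+o(1)}{\mathcal T(c)}\qquad\text{as }c\to0.
\end{equation}

{\bf A limiting equilibrium}: Suppose that \eqref{growth} fails. Then $T^*=\infty$, and $\|\log\rho\|_{L^\infty}+\|b\|_{H^1}\le C$ on intervals $[t_n,t_n+1]$ with $t_n\to\infty$. Translate these intervals to $[0,1]$. By \eqref{diss}, $u_n\to0$ in $L^2(0,1;H^1)$. As in Lemma \ref{closure}, a subsequence satisfies, uniformly in time,
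\[
\rho_n\rightharpoonup\bar\rho\ \text{ weakly-}*\text{ in }L^\infty(\T_e),\qquad b_n\to\bar b\ \text{ in }L^r(\T_e)\text{ for all }r<\infty.
\]
The limits do not depend on time, and $\bar b\in H^1$.

Strong convergence of the density follows from a standard argument, compare \cite{FP}. The fields $w_n=\nabla\Delta^{-1}(\rho_n-\bar\rho)$ are bounded in $W^{1,4}$ and tend to zero uniformly. Also, $\partial_tw_n=-\nabla\Delta^{-1}\nabla\cdot(\rho_nu_n)\to0$ in $L^2$. Test the momentum equation with $\zeta(t)w_n$, where $0\le\zeta\in C_c^\infty(0,1)$. The terms containing $u_n$ tend to zero. So does the magnetic term, because $J_n\times b_n$ is bounded in $L^1$. Using also the weak convergence of $\rho_n$, we obtain
\[
\iint\zeta\,\big(P(\rho_n)-P(\bar\rho)\big)(\rho_n-\bar\rho)\,dx\,dt\to0.
\]
Hence $\rho_n\to\bar\rho$ in $L^2((0,1)\times\T_e)$, and $\nabla P(\bar\rho)=\bar J\times\bar b$.

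The right side of this equation lies in $L^r$ for all $r<2$, so $\bar\rho\in W^{1,r}$. Its third component gives $\bar b\cdot\nabla\bar b_3=0$, and its scalar product with $\bar b$ gives $\bar b\cdot\nabla\bar\rho=0$. Therefore
\[
\vartheta:=\bar b_3/\bar\rho\in W^{1,3/2}(\T_e),\qquad\bar b\cdot\nabla\vartheta=0.
\]
Choose smooth $\vartheta_n\to\vartheta$ in $W^{1,3/2}$. From now on we evaluate the $n$-th solution at a time in $[0,1]$ chosen so that $\rho_n\to\bar\rho$ in $L^2(\T_e)$. Then
\begin{equation}\label{err}
\|b_n\cdot\nabla\vartheta_n\|_{L^1}+\|b_{n,3}-\rho_n\vartheta_n\|_{L^1}\to0.
\end{equation}

{\bf The contradiction}: Let $\Gamma_c^n$ be the transported curves at these times. Comparing $\vartheta_n$ with its mean for the measure $\rho_n\,dl/|\nabla\psi_n|$, we get
\[
\max_{\Gamma_c^n}|\vartheta_n-\theta(c)|\le\oint_{\Gamma_c^n}\Big(|b_n\cdot\nabla\vartheta_n|+\frac{|b_{n,3}-\rho_n\vartheta_n|}{\mathcal T(c)}\Big)\frac{dl}{|\nabla\psi_n|}.
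\]
By the coarea formula and \eqref{err}, the right side tends to zero in $L^1(0,c_0)$. Along a subsequence, it tends to zero for all $c$ in a set of full measure.

Take small $c'<c$ in this set, and let $A_n$ be the ring between $\Gamma_c^n$ and $\Gamma_{c'}^n$. Conservation of mass gives $|A_n|\le Cc\log(1/c)$. It also bounds from below the area inside $\Gamma^n_c$. The regular level sets of $\vartheta_n$ at heights between $\theta(c)$ and $\theta(c')$ separate the two curves, except for a set of heights of measure $o(1)$. Each separating level set contains a closed curve around $\Gamma_c^n$. By the isoperimetric inequality in the plane, its length is bounded below. The coarea formula now gives
\[
|\theta(c)-\theta(c')|\le C\liminf_{n\to\infty}\int_{A_n}|\nabla\vartheta_n|\,dx\le C\big(c\log(1/c)\big)^{1/3}.
\]
Letting $c'\to0$, we contradict \eqref{loglaw} for small $c$.
\end{proof}

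For the field \eqref{cell} we have $\psi_0=-\frac\varepsilon{2\pi}\sin2\pi x_1\sin2\pi x_2$. The boundary of $[0,1/2]^2$ is a separatrix loop with $\theta_*=\tb_3$ and $N=1$. This proves the first assertion of Remark \ref{explicit}.

\subsection{Islands near a non-Diophantine field}
\begin{proof}[Proof of Theorem \ref{sheet}]
Fix a small $\epsilon>0$. Let $k\in\Z^3\setminus\{0\}$ be a vector to be chosen later, and put $h=\epsilon|k|^{-m}$. The constants $C$ depend only on $m$ and $\tb$.

{\bf A rational direction}: Let $w\in k^\perp$ be a unit vector such that the projection of $\tb$ on $k^\perp$ is a multiple of $w$. Put $R=4(1+|\tb|)|k|/h$. Every point of $k^\perp=k\times\R^3$ is within $|k|$ of the lattice $k\times\Z^3$. So there is a nonzero $\xi\in\Z^3\cap k^\perp$ with $|\xi-Rw|\le|k|$. Then $|\xi|\le2R$, and $e=\xi/|\xi|$ satisfies $|e-w|\le2|k|/R$. In the orthonormal basis $(k/|k|,\ e\times k/|k|,\ e)$ we have
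\[
\tb_1=\tb\cdot k/|k|,\qquad|\tb_2|\le h/2.
\]
A nonzero period of $\T_e$ has length $|n\times\xi|/|\xi|$ for some $n\in\Z^3$, and this is at least $1/|\xi|$.

{\bf A shear}: Add $h\sin(2\pi k\cdot x)=h\sin(2\pi|k|x_1)$ to the second component of $\tb$. This perturbation is divergence-free, has mean zero, and has $C^m$ norm at most $C\epsilon$. The second component now has a zero at which $\cos(2\pi|k|x_1)\ge\sqrt3/2$. Move the origin to this zero. The stream function is then $\Psi(x_1)-\tb_1x_2$, where
\[
\Psi(0)=\Psi'(0)=0,\qquad\Psi''\ge h\quad\text{for }|x_1|\le\epsilon/|k|.
\]

{\bf An island}: Put $\ell=\epsilon/(|k||\xi|)$ and $A=\epsilon h\ell^{m+2}$. Fix $\chi,V\in C_c^\infty(-4,4)$ with $\chi=1$ on $[-1,1]$ and $V(y)=y^3-3y$ on $[-3,3]$. For $\epsilon$ small, the square $[-4\ell,4\ell]^2$ embeds in $\T_e$. Add the periodic extension of $A\chi(x_1/\ell)V(x_2/\ell)$ to the stream function. This changes the field by at most $CA\ell^{-m-1}\le C\epsilon$ in $C^m$. For $|x_1|\le\ell$ and $y=x_2/\ell\in[-3,3]$, the new stream function is
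\[
\psi_0=\Psi(x_1)+A\big(y^3-(3+\delta')y\big),\qquad\delta'=\tb_1\ell/A.
\]
From the definitions, $\ell/A\le C\epsilon^{-r}|k|^r$ for some $r=r(m)$. Since $\tb$ is not Diophantine, we can now choose $k$ so that $|\delta'|\le1/100$.

Let $y_0=(1+\delta'/3)^{1/2}$. The cubic has a nondegenerate maximum at $-y_0$ and a nondegenerate minimum at $y_0$, and it returns to the maximum value at $2y_0<3$. The depth of this well is less than $10$, while $\Psi(\pm\ell)\ge h\ell^2/2\ge10A$. Hence $\psi_0$ has a saddle with a homoclinic loop inside the rectangle, and the loop surrounds a nondegenerate minimum. After subtracting a constant from $\psi_0$, this is a separatrix loop $\Gamma_0$.

{\bf The third component}: Put $b_{0,3}=\tb_3+g$, where $g\in C^\infty(\T_e)$ has mean zero and $\|g\|_{C^m}\le\epsilon$. Choose $g$ to vanish near the saddle, and to be nonnegative and not identically zero on $\Gamma_0$. Then \eqref{Nne} holds.

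The value of $g$ at the minimum of $\psi_0$ can still be adjusted. If $b_{0,3}\ne0$ there, the line through this point in the direction $e$ is a closed field line. Its linearized Poincar\'e map is conjugate to a rotation by a fixed nonzero multiple of $1/b_{0,3}$. We choose the value of $g$ so that this angle is not in $\pi\Z$. Then $b_0\in\cE(\tb)$ and $\|b_0-\tb\|_{C^m}\le C\epsilon$. We take $C\epsilon<\varepsilon$ and apply Lemma \ref{sep}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{iff}]
The Wu--Zhai theorem shows that (i) implies (ii). The Sobolev embedding shows that (ii) implies (iii). By Theorem \ref{sheet}, (iii) implies (i).
\end{proof}

\subsection{The incompressible system}\label{incomp}
In the definition of $\cK_M$ we now take $\bar\rho=1$ and let $\bar p$ be a function of mean zero with $\nabla\bar p=\bar J\times\bar b$. Section 2 and the proof of Proposition \ref{dense} are unchanged. They use the relation between $\bar\rho$ and $\bar p$ only to know that $\bar\rho$ is uniformly Lipschitz and is constant wherever $\bar p$ is.

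Consider a global solution with $\int u\,dx=0$ and with $b$ bounded in $C^{1,\alpha}$. Then $u$ solves the Navier--Stokes equations with a bounded force, so $Y=1+\|\nabla u\|_{L^2}^2$ satisfies $Y'\le CY^3$. As in Lemma \ref{hoff}, \eqref{diss} shows that $u$ is bounded in $H^1\subset L^6$. Duhamel's formula on unit time intervals then bounds $u$ successively in $L^r$ for all $r<\infty$, in $C^{1/2}$, and in $C^1$. In \eqref{class} we replace $\|\dot u\|_{L^6}$ by $\|\nabla u\|_{L^\infty}$, which makes Lemma \ref{compact} immediate. Lemma \ref{closure} holds with divergence-free test functions. This proves Theorem \ref{generic}.

In Lemma \ref{sep} the argument for the density is not needed, and $\vartheta=\bar b_3$. The identity $\bar b\cdot\nabla\bar b_3=0$ again comes from the third component of the momentum equation. This proves Theorem \ref{sheet}. Theorem \ref{iff} follows when the Wu--Zhai theorem is replaced by its incompressible counterpart \cite{CZZ}, which gives global existence and decay in $H^{r+4}$ for small mean-zero perturbations in $H^{4r+7}$ under \eqref{dio}.

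Finally, take $u_0=0$ and the field \eqref{cell}. Since $\psi_0$ is an eigenfunction of the Laplacian, the planar magnetic force is a gradient. The solution therefore has $v=0$ and $\psi=\psi_0$, and
\[
\partial_tu_3-\mu\Delta u_3=\nabla^\perp\psi_0\cdot\nabla b_3,\qquad\partial_tb_3=\nabla^\perp\psi_0\cdot\nabla u_3.
\]
This linear symmetric hyperbolic-parabolic system has a global smooth solution. By Lemma \ref{sep} its current is unbounded in $L^2$, which completes the proof of Remark \ref{explicit}.

\end{document}
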